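\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prog}{\mathsf{e}}
\newcommand{\step}[2]{\par\medskip\noindent\textsc{\textbf{Step #1}: #2.}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\title{Non-computability of two-dimensional Euler flows and absence\\
of a rate of convergence for the $\alpha$-Euler equations}
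\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a computable initial vorticity on the $2$-dimensional torus, belonging to $L^p$ for every $p<\infty$, for which the unforced Euler equations have no computable Lagrangian solution. At no time $t\in(0,1]$ can an algorithm approach the set of these solutions with a computable error bound, even if it may aim at a different solution at each step or return a statistical ensemble. In particular, the solutions of the $\alpha$-Euler equations approach this set, but at no computable rate. We also determine the exact degree of unsolvability of the problem. The proof uses a cascade of unstable vortex octagons, which carries a sign from an arbitrarily small scale to the unit scale in every external field with small Lipschitz constant.
\end{abstract}

\section{Introduction}

This paper concerns the approximation of the incompressible Euler equations
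\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t\omega+u\cdot\nabla\omega=0,\quad u=K_{\T}\ast\omega, &\text{on}\quad(0,1)\times\T,\\
\omega(0,\cdot)=\omega_0, &\text{on}\quad\T,
\end{cases}
\end{equation}
where $K_{\T}$ is the Biot--Savart kernel and $\omega_0$ is unbounded. Our model approximation is the $\alpha$-Euler system
\begin{equation}\label{eq:alpha}
\begin{cases}
\partial_tq^\alpha+u^\alpha\cdot\nabla q^\alpha=0,\quad u^\alpha=(\mathrm I-\alpha\Delta)^{-1}K_{\T}\ast q^\alpha, &\text{on}\quad(0,1)\times\T,\\
q^\alpha(0,\cdot)=\omega_0, &\text{on}\quad\T.
\end{cases}
\end{equation}
Like other Large Eddy Simulation models, it rests on the expectation that the large scales of a flow can be computed to a prescribed accuracy by choosing a fine enough filter.

For $\omega_0\in L^p$ with $p>1$, Abbate, Crippa and Spirito \cite{ACS} proved that subsequences of $(u^\alpha,q^\alpha)$ converge strongly to Lagrangian, energy-conserving solutions of \eqref{eq:euler}. For $p=\infty$ they obtained a rate. For $p<\infty$ they bounded the error on the vorticity in terms of the error on the velocity, and the latter tends to zero only by compactness. Compactness plays the same role for mollified data \cite{DM}, vanishing viscosity \cite{CCS1}, vortex blobs \cite{CCS2}, spectral viscosity \cite{LM} and Monte Carlo approximations of statistical solutions \cite{LMP}.

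It is now known that uniqueness fails for $p<\infty$. This was shown by Vishik \cite{Vishik} with an external force, and recently without force, in the plane, by Choi \cite{Choi}, Coiculescu \cite{Coi} and Hou, Qin, Song and Zhang \cite{HQSZ}. A scheme therefore cannot be expected to converge to a solution prescribed in advance. The basic question for approximation remains: can one compute \emph{some} solution, or at least bound the distance of an approximation from the \emph{set} of solutions? Non-uniqueness does not settle this. In the example of \cite{Coi}, for instance, one solution is stationary and needs no computation.

Our first result answers the question in the negative, with a single datum for all schemes. We set
\[
\mathcal S(t):=\{u(t):\ (u,\omega)\text{ is a Lagrangian solution of \eqref{eq:euler}}\}\subset L^2(\T).
\]
Lagrangian solutions include all distributional solutions with $\omega\in L^\infty_tL^2_x$. A function is \emph{computable} in $L^p$ if an algorithm, given $n$, returns a trigonometric polynomial with rational coefficients within distance $2^{-n}$ of it. See \textsc{Section \ref{sec:prelim}} for the definitions.

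\begin{thm}\label{thm:main}
There exists $\omega_0$ with zero mean, bounded from below, computable in $L^p(\T)$ for every $p<\infty$ and belonging to $W^{1,r}(\T)$ for every $r<2$, with the following property. Let $t\in(0,1]$, and consider any algorithm which, given $n$, returns a finite non-empty list $\mathcal E_n$ of vector-valued trigonometric polynomials with rational coefficients. Then, for infinitely many $n$, at least half of the members $v$ of $\mathcal E_n$ satisfy
\[
\dist_{L^2}(v,\mathcal S(t))>2^{-n}.
\]
In particular, no Lagrangian solution has a computable velocity at any time $t\in(0,1]$.
\end{thm}

The running time is not restricted, so $2^{-n}$ can be replaced by any computable rate. The algorithm may be designed for this particular $\omega_0$ and $t$. Statistical solutions are covered as well: by Markov's inequality, no probability measure on $\mathcal S(t)$ is approximated at a computable rate, in Wasserstein distance, by a computable sequence of empirical measures. For \eqref{eq:alpha} we obtain the following.

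\begin{corollary}\label{cor:alpha}
Let $\omega_0$ be as in \textsc{Theorem \ref{thm:main}} and let $t\in(0,1]$ be rational. Then $\dist_{L^2}(u^\alpha(t),\mathcal S(t))\to0$ as $\alpha\to0$, but
\[
\limsup_{n\to\infty}\frac{\dist_{L^2}(u^{\alpha_n}(t),\mathcal S(t))}{\gamma_n}=\infty
\]
for all computable sequences of positive rationals $\alpha_n\to0$ and $\gamma_n\to0$.
\end{corollary}

Thus even the rate $1/\log\cdots\log(1/\alpha)$ fails, for any number of logarithms and along any computable subsequence. The convergence theorem of \cite{ACS} has no effective version for finite $p$. The datum is specially built and we make no claim about typical data. However, data with the same property on a shorter time interval are dense, see \textsc{Remark \ref{rem:dense}}.

Our second theorem identifies the obstruction exactly. For $\sigma\in\{+,-\}$, let $E_\sigma$ be the set of integers $\prog$ such that the $\prog$-th program, on input $\prog$, halts with output $\sigma$. A \emph{separator} is a function $\mathbb N\to\{+,-\}$ that equals $\sigma$ on $E_\sigma$ for both signs. Separators have the same computational strength as the complete consistent extensions of Peano arithmetic \cite{JS}.

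\begin{thm}\label{thm:degree}
Let $\omega_0$ be as in \textsc{Theorem \ref{thm:main}} and let $t\in(0,1]$. From any element of $\mathcal S(t)$, given to arbitrary accuracy, one can compute a separator. Conversely, from any separator one can compute, in $C([0,1];L^2)$, the velocity of a Lagrangian solution for every zero-mean initial vorticity that is computable in $L^2$.
\end{thm}

The analogous phenomenon for Peano's existence theorem is due to Aberth \cite{Aberth} and to Pour-El and Richards \cite{PR}, and its logical strength was determined by Simpson \cite{Simpson}. We borrow their plan of assigning one switch to each program. For an ordinary differential equation, the switches can be written into the right-hand side and isolated from each other. Here the equation is fixed and nonlocal. Pour-El and Richards later asked about computability for the nonlinear equations of physics; see \cite{SZZ}, where local strong solutions of the Navier--Stokes equations are shown to be computable. The undecidability theorem of \cite{CMP} is of a different kind, since it concerns the behaviour over unbounded times of smooth Euler flows on a specially constructed manifold.

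The idea of passing an instability outwards through infinitely many scales is that of \cite{Choi,Coi,HQSZ}. Unstable point-vortex configurations coupled through a multipole moment appear in \cite{Choi,HQSZ}, and concentric positive rings with a scaling like ours appear in \cite{Coi}. The new difficulty is that each of our switches moves in the field of all the others. This field depends on the solution, so the datum cannot be tuned to compensate for it, and it can be arbitrarily large compared with the initial signal. \textsc{Proposition \ref{prop:switch}} provides a cascade whose outcome is decided by its innermost scale in \emph{every} such field. Its proof does not use the results of those papers.

\subsubsection*{Organization of the paper}
\textsc{Section \ref{sec:prelim}} contains the definitions, the known results we use and a confinement lemma. In \textsc{Section \ref{sec:switch}} we construct the switch. In \textsc{Section \ref{sec:rate}} we assemble the initial datum and prove \textsc{Theorem \ref{thm:main}}, \textsc{Corollary \ref{cor:alpha}} and \textsc{Theorem \ref{thm:degree}}.

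\section{Notations and preliminary results}\label{sec:prelim}

\subsection{Notations}
We write $\T=\mathbb R^2/\mathbb Z^2$, identify $\mathbb R^2$ with $\C$, and set $x^\perp=ix$ and $\curl u=\partial_1u_2-\partial_2u_1$. The kernel $K_{\T}$ belongs to $L^{4/3}$ and has zero mean. For $|z|\le1/2$,
\begin{equation}\label{eq:kernel}
2\pi K_{\T}(z)=K(z)+K_0(z),\qquad K(z):=\frac i{\bar z},\qquad K_0\text{ smooth}.
\end{equation}
Note that $|K(z)-K(z')|=|z-z'|/(|z||z'|)$. The \emph{centre} of a compactly supported $\rho\ge0$ is its centre of mass, and its \emph{radius} is the largest distance from the centre to a point of the support.

A family of functions is computable if a single algorithm, given the index, computes all of them. No separator $\mathfrak s$ is computable: if the $\prog$-th program computed $-\mathfrak s$, then $\prog\in E_{-\mathfrak s(\prog)}$, which is absurd. Our construction depends on finitely many rational constants. We prove that they exist, which is enough for the existence of the algorithms that use them.

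\subsection{The Euler and the $\alpha$-Euler equations}

\begin{definition}
Let $\omega_0\in L^2(\T)$ have zero mean. A couple $(u,\omega)$ with $\omega\in C([0,1];L^2)$ and $u=K_{\T}\ast\omega$ is a \emph{Lagrangian solution} of \eqref{eq:euler} if $\omega(t)\circ X_t=\omega_0$, where the maps $X_t$ are measure preserving and almost everywhere invertible, and $X_t(x)=x+\int_0^tu(s,X_s(x))\,ds$ for almost every $x$.
\end{definition}

By the DiPerna--Lions theory \cite{DL}, this is the notion used in \cite{ACS}, and every distributional solution of \eqref{eq:euler} with $\omega\in L^\infty_tL^2_x$ is Lagrangian. We recall the case $p=2$ of \cite[Theorems 1.1 and 2.1]{ACS}.

\begin{thm}\label{thm:ACS}
Let $\omega_0\in L^2(\T)$ have zero mean. For $\alpha>0$, the system \eqref{eq:alpha} has a unique solution with $q^\alpha\in L^\infty_tL^2_x$, and $\|q^\alpha(t)\|_{L^2}=\|\omega_0\|_{L^2}$. Every sequence $\alpha\to0$ has a subsequence along which $u^\alpha$ converges in $C([0,1];L^2)$ to the velocity of a Lagrangian solution of \eqref{eq:euler}.
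\end{thm}

\subsection{Confinement of positive vorticity}

\begin{definition}
Let $\rho_0\in L^4(\C)$ be non-negative and compactly supported. A \emph{motion} of $\rho_0$ in a field of \emph{strength} $L(t)$ is a family $\rho(t)=(X_t)_\#\rho_0$, where the maps $X_t:\{\rho_0>0\}\to\C$ are essentially injective and preserve area, and for almost every $x$
\[
X_0(x)=x,\qquad \dot X_t(x)=(K\ast\rho+F)(t,X_t(x)).
\]
Here $F$ is bounded, and $F(t,\cdot)$ is $L(t)$-Lipschitz on the support of $\rho(t)$.
\end{definition}

Any part of $\rho_0$ also performs a motion, once the velocity generated by the rest is added to $F$. The next lemma adapts the localization argument of Marchioro and Pulvirenti \cite{MP} and the moment method of Iftimie, Sideris and Gamblin \cite{ISG}. The size of the vorticity enters only through a logarithm.

\begin{lemma}\label{lem:conf}
Let $\rho_0$ have mass in $[1,9]$ and radius at most $r$. In any motion on $[0,T]$, the radius of $\rho(T)$ is at most
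\[
CE^3\big(r+(YrT)^{1/3}\big),\qquad E:=\exp\Big(2\int_0^TL\Big),\quad Y:=\log\Big(2+\frac Tr\|\rho_0\|_{L^4}^{2/3}\Big),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Rescaling time, we may assume that the mass is $1$. The centre $b$ satisfies $\dot b=\int F\rho$. We measure positions from $b$ and set $J_j:=\int|x|^j\rho$. On the support, $|F(x)-\dot b|\le L(|x|+J_1)$. By symmetrization, for even $j\geq2$,
\[
\dot J_j\le\frac j2\iint\big||x|^{j-2}-|y|^{j-2}\big|\frac{|x\cdot y^\perp|}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy+2jLJ_j.
\]
The integral vanishes for $j=2$, so $J_1\le J_2^{1/2}\le rE$. For $j\ge4$, the inequality $|x\cdot y^\perp|\le\min(|x|,|y|)|x-y|$ gives $\dot J_j\le j^2J_1J_{j-3}+2jLJ_j$. Since $J_{j-3}\le J_j^{1-3/j}$, we obtain
\[
J_j^{3/j}\le E^3(r^3+3jrET)=:\varrho^3\qquad\text{on }[0,T].
\]
Hence the mass in $\{|y|>2\varrho\}$ is at most $2^{-j}$. We recall that $\int|x-y|^{-1}f(y)\,dy\le C\|f\|_{L^1}^{1/3}\|f\|_{L^4}^{2/3}$. Splitting the velocity integral at $|y|=2\varrho$, we find that a particle with $|x|\ge4\varrho$ satisfies
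\[
\frac{d|x|}{dt}\le\frac{J_1}{4\varrho^2}+C2^{-j/3}\|\rho_0\|_{L^4}^{2/3}+2L|x|.
\]
The first term is at most $\varrho/T$. For a suitable even $j\in[4,CY]$, the second is at most $r/T\le\varrho/T$. Gronwall's inequality gives $|x|\le6E\varrho$.
\end{proof}

\section{Transmission of a sign across the scales}\label{sec:switch}

We read the state of a switch from the translation-invariant complex quantity
\[
Q(\rho):=\iint(x-y)^4\rho(x)\rho(y)\,dx\,dy.
\]

\begin{prop}\label{prop:switch}
There exist an integer $n_0$, rationals $\delta,\theta\in(0,1)$, a number $\vartheta\in\mathbb Q+i\mathbb Q$, and non-negative functions $\rho^\infty$ and $\rho^{N,\sigma}$, for $N\ge n_0$ and $\sigma=\pm$, supported in the unit disc, such that the following holds.
\begin{itemize}
\item[(i)] Their masses are bounded away from zero, and they are bounded in $W^{1,r}$ for every $r<2$. For every $p<\infty$ they form a computable family in $L^p$, and $\|\rho^{N,\sigma}-\rho^\infty\|_{L^p}\le C_p2^{-N}$.
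\item[(ii)] Every motion of $\rho^{N,\sigma}$ on $[0,1]$, in any field of strength at most $\delta$, satisfies
\[
\sigma\re\big(\vartheta\,Q(\rho(t))\big)\ge1,\qquad\forall t\in[\theta,1].
\]
\end{itemize}
\end{prop}

The data consist of concentric rings of eight small vortices. If $\eps$ is the ratio of two consecutive radii, the interior of a ring forces its $k$-th angular mode with size $\eps^{k+2}$. The sign travels in the mode $k=4$, which is the most unstable one and overtakes the others. The map from the time at which a ring breaks up to the time at which the next one does will send a small interval into itself. For this reason errors do not accumulate from ring to ring.

\subsection{The unstable octagon}
Eight equal point vortices, seen from a passive particle at the origin, obey
\begin{equation}\label{eq:pv}
\dot z_j=\sum_{l\ne j}K(z_j-z_l)+\sum_lK(z_l),\qquad j\in\mathbb Z/8\mathbb Z.
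\end{equation}
Let $\zeta_j:=e^{i\pi j/4}$. Since $\sum_{l\ne j}K(\zeta_j-\zeta_l)=\frac{7i}2\zeta_j$, the substitution
\begin{equation}\label{eq:w}
z_j(s)=e^{7is/2}\zeta_je^{w_j(s)}
\end{equation}
turns \eqref{eq:pv} into an autonomous system $\dot w=G(w)$ on $\C^8$ with $G(0)=0$. Its real linearization is
\[
(Aw)_j=-7i\re w_j+i(\Lambda\bar w)_j-i\bar\zeta_j\sum_l\zeta_l\bar w_l,\qquad(\Lambda w)_j:=\sum_{l\ne j}\frac{w_j-w_l}{|\zeta_j-\zeta_l|^2}.
\]
Write $\zeta^k=(\zeta_j^k)_j$. For $0\le k\le4$, let $P_k$ be the orthogonal projection onto $V_k:=\C\zeta^k+\C\zeta^{-k}$, and set $\tilde w:=w-P_0w$. If $P_0w=w_\circ\zeta^0$, the homogeneity of \eqref{eq:pv} gives
\begin{equation}\label{eq:homog}
G(w)=\tfrac{7i}2\big(e^{-2\re w_\circ}-1\big)\zeta^0+e^{-2\re w_\circ}G(\tilde w).
\end{equation}

Each $V_k$ is invariant under conjugation and under $A$, and $\Lambda=k(8-k)/2$ on $V_k$. On $V_1$, the operator $A+\frac{7i}2$ maps $\C\zeta$ into $\C\zeta^{-1}$ and vanishes on $\C\zeta^{-1}$. On the other spaces, the equation $\dot w=Aw$ for $w=x+iy$ reads $\dot x=\Lambda y$, $\dot y=(\Lambda-7)x$. We recover the classical instability of the octagon \cite{Havelock}: for $s\ge0$,
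\begin{equation}\label{eq:semigroup}
\|e^{sA}(P_0+P_1+P_2)\|\le C(1+s),\qquad\|e^{sA}P_3\|\le Ce^{\lambda's},\qquad\|e^{sA}P_4\|\le Ce^{\lambda s},
\end{equation}
where
\[
\lambda:=\sqrt8,\qquad\lambda':=\sqrt{15}/2,\qquad \tfrac12<\lambda'/\lambda<0.685.
\]
On $V_4$ the eigenvalues are $\pm\lambda$. The unstable eigenvector is $e_+:=(\lambda+i)\zeta^4$, and the coordinate along it is $\psi((x+iy)\zeta^4):=(x+\lambda y)/(2\lambda)$.

The map $G$ commutes with the shift of the index, so the space $V_0\oplus V_4$ of $2$-periodic vectors is invariant. By the unstable manifold theorem, it contains a solution $W^+(s)=e^{\lambda s}e_++O(e^{2\lambda s})$ as $s\to-\infty$. Setting $W^-_j:=W^+_{j+1}$, we have two solutions
\begin{equation}\label{eq:W}
W^\sigma(s)=\sigma e^{\lambda s}e_++O(e^{2\lambda s}),\qquad s\to-\infty.
\end{equation}
Their configurations satisfy $z_{j+2}=iz_j$. Hence the last sum in \eqref{eq:pv} vanishes, and $\sum_j|z_j|^2$ and $\prod_{j\ne l}|z_j-z_l|$ are conserved. It follows that $W^\sigma$ is global, and that the distances $|z_j-z_l|$ and $|z_j|=|z_j-z_{j+4}|/2$ are bounded above and away from zero. In particular, $G$ and its derivatives are bounded in a fixed neighbourhood of $W^\sigma(\mathbb R)$. Along $W^\sigma$ we have
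\begin{equation}\label{eq:Theta}
\sum_jz_j^k=0\quad(k=1,2,3),\qquad\sum_jz_j^4=\sigma e^{14is}\Theta(s),\qquad\Theta:=\sum_j(-1)^je^{4W_j^+}.
\end{equation}
The function $\Theta$ is bounded, and $\Theta(s)\sim32(\lambda+i)e^{\lambda s}$ as $s\to-\infty$.

\subsection{Choice of the parameters and of the data}
Let $\mu_0\ge1000$ be an absolute constant, which is fixed in Step 5 below. The function $\xi\mapsto\int_{\mathbb R}e^{-\xi s}\Theta(s)\,ds$ is holomorphic for $0<\re\xi<\lambda$. By Fourier uniqueness it is not identically zero, so its zeros are isolated. We can therefore fix a rational $\mu\ge\mu_0$ such that
\[
c:=\frac{\lambda-i}{2\lambda}\int_{\mathbb R}e^{-\xi s}\Theta(s)\,ds\ne0,\qquad\text{where}\quad\xi:=\frac\lambda\mu-i\beta,\quad\beta:=14\Big(1-\frac1\mu\Big).
\]
Fix $s_0$ with $\Theta(s_0)\ne0$. Take $h\in(0,1)$ so small that
\begin{equation}\label{eq:window}
|e^{14ix}\Theta(s_0+y)-\Theta(s_0)|\le\tfrac12|\Theta(s_0)|\qquad\text{for }|x|\le h,\ |y|\le2h,
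\end{equation}
and that $\re e^{-\xi x}=e^{-\lambda x/\mu}\cos\beta x$ lies in $(e^{-\lambda h},e^{\lambda h})$ for $|x|\le h$. Then choose rationals $c_*>0$ and $T_*$ with $ce^{i\beta T_*}/c_*$ so close to $1$ that
\begin{equation}\label{eq:trap}
e^{-\lambda h}<c_*^{-1}\re\big(ce^{i\beta T_*}e^{-\xi x}\big)<e^{\lambda h}\qquad\text{for }|x|\le h.
\end{equation}
For $n\ge n_0$ we define
\[
T_n:=T_*+\frac{2\pi n}\beta,\qquad\eps_n^6:=\frac{e^{-\lambda(T_n-T_{n+1}/\mu)}}{c_*},\qquad\kappa_n:=e^{-n^{3/2}},
\]
and the radii $r_{n_0}:=1/2$, $r_{n+1}:=\eps_nr_n$.

The integer $n_0$ is chosen last, and all inequalities below are claimed for $n_0$ large. Constants $C$ may depend on the parameters just fixed, but not on $n_0$, $n$, $N$ or the motion. Constants $C_0$ are absolute, and in particular independent of $\mu$.

We have $\eps_{n+1}=e^{-\nu}\eps_n$ with $\nu=\pi\lambda/42<0.22$, and $e^{-\lambda T_n}$ is a constant multiple of $\eps_n^{6\mu/(\mu-1)}$. Consequently
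\begin{equation}\label{eq:sizes}
\eps_n^{6.01}\le e^{-\lambda T_n}\le\eps_n^6,\qquad e^{-\lambda T_{n+1}/\mu}\ge\eps_n^{0.01},\qquad\mu^{-n}\le\eps_n^{10},
\end{equation}
\begin{equation}\label{eq:geom}
\sum_{n_0\le m<n}\mu^{m-n}\eps_m^\gamma\le C_0\mu^{-1}\eps_n^\gamma\qquad\text{for }0\le\gamma\le10.
\end{equation}
We often absorb factors $n^C$ and $e^{C\sqrt n}$ into an arbitrarily small power of $\eps_n$.

Let $\phi$ be the standard radial mollifier, of mass $1$ and supported in the unit disc, and let $\phi_\kappa:=\kappa^{-2}\phi(\cdot/\kappa)$. The $n$-th \emph{ring} is the sum of eight \emph{blobs},
\[
\rho_n(x):=\mu^n\sum_j\phi_{\kappa_n}\Big(\frac x{r_n}-\zeta_je^{w_j^n(0)}\Big).
\]
We let $\rho^\infty$ be the sum of all the rings $n\ge n_0$, with $w^n(0)=0$. We let $\rho^{N,\sigma}$ be the sum of the central blob $\mu^{N+1}\phi_{\kappa_{N+1}}(x/r_{N+1})$ and of the rings $n_0\le n\le N$, with
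\[
w^n(0)=0\quad\text{for }n<N,\qquad w^N(0)=\sigma e^{-\lambda T_N}e_+.
\]

\subsection{Proof of Proposition \ref{prop:switch}}
We have $\|\rho_n\|_{L^p}\le C\mu^n\kappa_n^{-2}r_n^{2/p}$ and $\|\nabla\rho_n\|_{L^r}\le C\mu^n\kappa_n^{-3}r_n^{2/r-1}$, and the same bounds with $n=N+1$ for the central blob. Moreover, $\log r_n\sim-\nu n^2/2$, and all the terms are given by explicit formulas. This proves (i).

For (ii), let $t_n:=\mu^{-n}(T_n+\sqrt n)$. We consider a motion of $\rho^{N,\sigma}$ in a field $F$ of strength at most $1$, on a time interval contained in $[0,t_{n_0}]$. The data and the time will be rescaled in the last step.

\step1{Bootstrap assumptions}
The \emph{cluster} $\rho_{>n}$ consists of the rings $m>n$ and the central blob, transported by the motion. Let $b_n(t)$ be its centre. In the \emph{units of level $n$}, position is $z=(x-b_n)/r_n$, time is $s=\mu^nt$, and mass is divided by $\mu^nr_n^2$. The kernel is then still $K$, the blobs of the $n$-th ring have mass $1$, the cluster has mass $O(\eps_n^2)$, and $F$ has strength at most $\mu^{-n}\le\eps_n^{10}$. The centres $z_j$ of the eight blobs define a continuous function $w^n(s)$ through \eqref{eq:w}.

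We assume that up to a time $t_*$, for every $n_0\le n\le N$ and in the units of level $n$:
\begin{itemize}
\item[(a)] for $t\le t_n$, the blobs of $\rho_n$ have radius at most $\eps_n^{10}$, and $\rho_{>n}$ has radius at most $\eps_n^{0.99}$;
\item[(b)] for $t\le t_n$, $\ \min_{|\tau-T_n|\le h}|w^n(s)-W^\sigma(s-\tau)|\le\eps_n^{1/4}$;
\item[(c)] for $s\le T_n/500$, $\ |\tilde w^n(s)|\le\eps_n^{3.9}e^s$ and $|P_4w^n(s)|\le\eps_n^5$.
\end{itemize}
These are finitely many conditions on continuous quantities, and they hold strictly at $t=0$. We shall show that they hold strictly up to $t_*$. They then hold throughout the motion.

From now on we fix $n$, consider times $t\le\min(t_*,t_n)$, and write $\eps=\eps_n$ and $w=w^n$. By (b), the centres $z_j$ are bounded and stay away from each other and from the origin, and $|w|\le C\sqrt n$. For $m<n$ we have $\mu^mt\le\mu^mt_{m+1}\le T_m/500$. So (c) applies to all the outer rings, and by \eqref{eq:sizes} it gives $|\tilde w^m|\le\eps_m^{3.89}$.

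\step2{The field of the rings}
For $m\le n$, in the units of level $m$ and for $|y|\le\eps_m^{0.99}$, let $I_k^m(y):=\int(z-y)^{-k}\rho_m(z)\,dz$. The complex conjugate of the velocity generated by $\rho_m$ at the point $y+z$ is $i\sum_{k\ge1}I_k^m(y)z^{k-1}$, for small $z$. For $1\le k\le7$ we have $\sum_j(\zeta_j-y)^{-k}=O(|y|^{8-k})$. Comparing the ring with the regular octagon that corresponds to $P_0w^m$, we get
\begin{equation}\label{eq:I}
\begin{gathered}
|I_k^m(y)|\le C_0^k\quad(k\ge1),\qquad|I_k^m(y)|\le C_0\big(|\tilde w^m|+|y|^{8-k}+\eps_m^{10}\big)\quad(k\le7),\\
|I_4^m(0)|\le C_0\big(|P_4w^m|+|\tilde w^m|^2+\eps_m^{10}\big).
\end{gathered}
\end{equation}

Let $U$ be the velocity generated by all the rings $m<n$, in the units of level $n$. If $n=n_0$, then $U=0$. Otherwise, let $z_*$ be the position of $b_{n-1}$. It equals $\sum_jz_j/(8+O(\eps^2))$, so $|z_*|\le C\min(1,|\tilde w|)$. We have
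\[
\overline{U(z)}=\sum_{k\ge1}H_k(z-z_*)^{k-1},\qquad H_k=i\sum_{m<n}\mu^{m-n}\Big(\frac{r_n}{r_m}\Big)^{k-2}I_k^m(y_m),
\]
with $y_m:=(b_{n-1}-b_m)/r_m$. For $m=n-1$ we have $y_m=0$ and $r_n/r_m\le C\eps$. For $m\le n-2$ we have $|y_m|\le\eps_m^{0.99}$ by (a), and $r_n/r_m\le C\eps^2$. Therefore (c), \eqref{eq:geom} and \eqref{eq:I} yield
\begin{equation}\label{eq:H}
\begin{gathered}
|H_2|\le C_0\mu^{-1}\eps^{3.9}e^{s/\mu}\le\eps^{3.89},\qquad|H_3|\le C\eps^{4.89},\\
|H_k|\le C\eps^{6.89}\quad(4\le k\le7),\qquad|H_k|\le(C\eps)^{k-2}\quad(k\ge8).
\end{gathered}
\end{equation}

\step3{Confinement}
Each blob of $\rho_n$ moves in a field of strength at most $C$, for a time at most $Cn$. By \textsc{Lemma \ref{lem:conf}} with $r=\kappa_n$, its radius is at most $e^{Cn}\kappa_n^{1/3}<\eps^{10}$.

By \eqref{eq:I} with $k=2$ and by \eqref{eq:H}, the cluster moves in a field of strength at most $C\min(1,|\tilde w|+\eps)$. By (b) and \eqref{eq:W}, the integral of this strength over $[0,s]$ is at most $C+C(s-T_n)_+$. This integral does not depend on the choice of units.

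In the units of level $n+1$, the cluster has mass in $[1,9]$ and initial radius at most $2$. Its $L^4$ norm is at most
\[
C\sum_{m>n}\mu^{m-n}(r_m/r_{n+1})^{1/2}\kappa_m^{-3/2}\le e^{Cn^{3/2}},
\]
because each term is less than half the previous one. \textsc{Lemma \ref{lem:conf}} shows that, in the units of level $n$,
\begin{equation}\label{eq:radius}
\text{the radius of }\rho_{>n}\text{ is at most }\ Cn\,e^{C(s-T_n)_+}\,\eps<\eps^{0.99}.
\end{equation}
Thus (a) holds strictly. If $n=N$, we can apply the lemma with $r=\kappa_{N+1}$, and the radius of the cluster is at most $\eps^2$.

\step4{Equation for the centres}
Let $M_k:=\int z^k\rho_{>n}$. Then $M_1=0$ and $|M_k|\le C\eps^{2+0.99k}$, and the cluster generates at $z_j$ the velocity $i\sum_{k\geq0}\overline{M_k}\,\bar z_j^{-k-1}$.

The derivative $\dot z_j$ is the average over the $j$-th blob of the field acting on it, minus the average over the cluster of the field acting on the cluster. Dropping $F$ and replacing the blobs of $\rho_n$ by points produces an error $O(\eps^{10})$. Since $M_1=0$, the average over the cluster of a holomorphic function $\Phi$ is $\Phi(0)+O(\eps^{1.98}\sup_{|z|\le\eps^{0.99}}|\Phi''|)$. For $\Phi=\overline U$, this error is $O(\eps^{6.87})$. For the field of $\rho_n$, by \eqref{eq:I} with $k=3$, it contributes to $\dot z_j$ a term $v$, independent of $j$, with $|v|\le C(\eps^{1.98}|\tilde w|+\eps^{6.9})$.

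We divide by $z_j$ and use \eqref{eq:H} and the bound on $z_*$. This gives $\dot w=G(w)+f$, where
\[
f_j=\frac1{|z_j|^2}\Big(i\sum_{k\in\{0,2,3,4\}}\overline{M_k}\,\bar z_j^{-k}+\sum_{k\in\{2,3,8\}}\overline{H_k}\,\bar z_j^k+v\bar z_j\Big)+O\big(\eps^{6.85}+\eps^{3.89}|\tilde w|\big).
\]
The vector $(|z_j|^{-2}\bar z_j^{\pm k})_j$ lies in $V_k$ up to an error $O(|\tilde w|)$, where $V_8:=V_0$. The term with $M_0$ needs a finer observation: for $k\ne0$, the projection onto $V_k$ of the vector $|z_j|^{-2}=e^{-2\re w_j}$ is $O(|P_kw|+|\tilde w|^2)$. Using also $\eps^{3.89}|\tilde w|\le\eps^{7.78}+|\tilde w|^2$, we arrive at
\begin{equation}\label{eq:f}
\begin{aligned}
|f|&\le\eps^{1.9},\\
|(P_1+P_2)f|&\le C_0\mu^{-1}\eps^{3.9}e^{s/\mu}+\eps^{3.95}+\eps|\tilde w|,\\
|P_3f|&\le\eps^{4.8}+\eps|P_3w|+C|\tilde w|^2,\\
|P_4f-g|&\le\eps^{6.8}+\eps^{5.9}|w|+\eps|P_4w|+C|\tilde w|^2.
\end{aligned}
\end{equation}
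Here $g:=i\overline{M_4}e^{14is}\zeta^4$ is the signal. It satisfies
\begin{equation}\label{eq:g}
|g|\le\eps^{5.9},\qquad\psi(g)=\re\Big(\frac{\lambda-i}{2\lambda}M_4e^{-14is}\Big).
\end{equation}

\step5{The linear regime}
Define $s_1\in(T_n/2,T_n)$ by $e^{\lambda s_1}=\eps^{-5}$, and let
\[
D(s):=\eps^{3.7}+\eps^{4.7}e^{\lambda's}+\eps^{5.8}e^{\lambda s}.
\]
Then $D\le2\eps^{0.8}$ on $[0,s_1]$. Consider the largest initial subinterval of $[0,s_1]$ on which $|\tilde w|\le D$ and $|w_\circ|\le\eps$. On it, \eqref{eq:homog} and \eqref{eq:f} give $\re\dot w_\circ=O(\eps^{1.6})$ and $\im\dot w_\circ=O(|\re w_\circ|+\eps^{1.6})$. They also give
\[
P_kG(w)=AP_kw+O\big(\eps|P_kw|+D^2\big),\qquad k\ne0.
\]
Since $2\lambda'>\lambda$, we have
\[
\int_0^se^{\gamma(s-s')}D(s')^2\,ds'\le C\big(\eps^{7.4}e^{\gamma s}+D(s)^2\big)\qquad\text{for }\gamma\in\{\lambda',\lambda\}.
\]
We apply Duhamel's formula with \eqref{eq:semigroup}, recalling that $w(0)\in V_4$ and $|w(0)|\le C\eps^6$. For $k=3,4$, Gronwall's inequality absorbs the terms $O(\eps|P_kw|)$ at the cost of a factor $e^{C\eps n}\le2$. We obtain
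\begin{equation}\label{eq:linear}
\begin{aligned}
|P_0w|&\le\eps^{1.5},\\
|(P_1+P_2)w|&\le C_0(1+s)^2\big(\mu^{-1}\eps^{3.9}e^{s/\mu}+\eps^{3.95}+C\eps^{0.8}D\big),\\
|P_3w|&\le C\big(\eps^{4.8}e^{\lambda's}+D^2\big),\\
|P_4w|&\le C\big(\eps^{5.9}e^{\lambda s}+D^2\big).
\end{aligned}
\end{equation}
These bounds imply $|\tilde w|\le D/2$ and $|w_\circ|\le\eps/2$. Hence they hold for all $s\le\min(s_1,\mu^nt_*)$.

We choose $\mu_0$ so that the absolute constant in \eqref{eq:linear} satisfies $C_0(1+s)^2e^{s/1000}\le\frac12\mu_0e^s$ for all $s\ge0$. For $s\le T_n/500$ we have $e^{\lambda s}\le\eps^{-0.02}$ and $D\le2\eps^{3.7}$. Therefore \eqref{eq:linear} shows that (c) holds strictly.

Suppose that the time $s_1$ is reached. Then $|(P_0+P_1+P_2)w(s_1)|\le2\eps^{1.5}$, and $|P_3w(s_1)|\le C\eps^{4.8-5\cdot0.685}=C\eps^{1.375}$. In Duhamel's formula for $P_4w(s_1)$, all the terms other than the unstable components of $w(0)$ and of $g$ contribute $O(\eps^{1.6})$. Thus
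\begin{equation}\label{eq:a}
w(s_1)=ae^{\lambda s_1}e_++O(\eps^{1.37}),\qquad a:=\psi(w(0))+\int_0^{s_1}e^{-\lambda s}\psi(g(s))\,ds.
\end{equation}

\step6{Transmission of the sign}
We prove, by downward induction on $n$, that there is $\tau_n$ such that
\begin{equation}\label{eq:track}
|\tau_n-T_n|\le h,\qquad|w^n(s)-W^\sigma(s-\tau_n)|\le\eps_n^{1/3}\quad\text{for }t\le\min(t_*,t_n).
\end{equation}
This implies that (b) holds strictly. For $s\le s_1$, both $w(s)$ and $W^\sigma(s-\tau)$ are $O(\eps^{0.8})$ whenever $|\tau-T_n|\le h$. So we may assume that $s_1$ is reached. We first claim that
\begin{equation}\label{eq:sign}
a=\sigma e^{-\lambda\tau_n}\qquad\text{for some }\tau_n\text{ with }|\tau_n-T_n|\le h.
\end{equation}
If $n=N$, then $|g|\le\eps^9$ by the last remark in Step 3. So $a=\sigma e^{-\lambda T_N}(1+o(1))$, where $o(1)$ refers to $n_0\to\infty$, and \eqref{eq:sign} follows.

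Let $n<N$. Write $M_4(s)=\mu\eps^6\widetilde M(\mu s)$, where $\widetilde M$ is the fourth complex moment of $\rho_{>n}$ about its centre, in the units of level $n+1$. By \eqref{eq:g},
\[
a=\eps^6\re\Big(\frac{\lambda-i}{2\lambda}\int_0^{\mu s_1}e^{-(\lambda+14i)s/\mu}\,\widetilde M(s)\,ds\Big).
\]
Set $S:=T_{n+1}+\sqrt{n+1}$, and note that $S<\mu s_1$. The induction hypothesis, (a) and \eqref{eq:Theta} give
\[
\widetilde M(s)=\sigma e^{14is}\Theta(s-\tau_{n+1})+O(\eps^{1/3}),\qquad0\le s\le S.
\]
For $S\le s\le\mu s_1$ we no longer follow the inner rings, but $|\widetilde M(s)|\le Cn^4$ by \eqref{eq:radius}. We replace $\widetilde M$ by its leading term and extend the integral to $\mathbb R$. This changes the integral by at most
\[
C\eps^{1/3}+Cn^4e^{-\lambda S/\mu}+Ce^{-\lambda T_{n+1}}=o\big(e^{-\lambda T_{n+1}/\mu}\big),
\]
by \eqref{eq:sizes}. Write $\tau_{n+1}=T_{n+1}+x$ with $|x|\le h$. Since $e^{i\beta T_{n+1}}=e^{i\beta T_*}$, the definitions of $c$ and $\eps_n$ give
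\[
a=\sigma e^{-\lambda T_n}\Big(c_*^{-1}\re\big(ce^{i\beta T_*}e^{-\xi x}\big)+o(1)\Big).
\]
Now \eqref{eq:sign} follows from the strict inequalities in \eqref{eq:trap}.

Let $d(s):=w(s)-W^\sigma(s-\tau_n)$. By \eqref{eq:W}, \eqref{eq:a} and \eqref{eq:sign}, we have $|d(s_1)|\le C\eps^{1.37}$. For $s_1\le s\le T_n$, as long as $|d|\le\eps^{1/3}$,
\[
|\dot d-Ad|\le C\big(e^{\lambda(s-T_n)}+\eps^{1/3}\big)|d|+\eps^{1.9}.
\]
The coefficient of $|d|$ has bounded integral, and $\|e^{sA}\|\le Ce^{\lambda s}$. Hence
\[
|d(s)|\le C\eps^{1.37}e^{\lambda(s-s_1)}\le C\eps^{0.36}.
\]
On $[T_n,T_n+\sqrt n]$ we have $|\dot d|\le C|d|+\eps^{1.9}$, so $|d|\le Ce^{C\sqrt n}\eps^{0.36}<\eps^{1/3}$. This proves \eqref{eq:track} and closes the bootstrap.

\step7{Conclusion}
In the units of level $n_0$, it follows from (a), \eqref{eq:Theta} and \eqref{eq:track} that
\[
Q(\rho)=16\sigma e^{14is}\Theta(s-\tau_{n_0})+O(\eps_{n_0}^{1/3}).
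\]
Let $Q_0:=16e^{14i(T_{n_0}+s_0)}\Theta(s_0)$. By \eqref{eq:window}, we have $|\sigma Q(\rho)-Q_0|\le\frac23|Q_0|$ whenever $|s-T_{n_0}-s_0|\le h$. The corresponding range of $t$ is independent of $N$, of $\sigma$ and of the motion. It contains an interval $[\theta\delta,\delta]$ with rational $\theta,\delta\in(0,1)$.

Finally, we multiply all the data by $\delta$, which preserves (i). A motion of the new data on $[0,1]$ with strength at most $\delta$ is a time rescaling of a motion of the old data on $[0,\delta]$ with strength at most $1$. Property (ii) follows by taking $\vartheta\in\mathbb Q+i\mathbb Q$ of large modulus, with argument close to that of $\overline{Q_0}$. \qed

\section{Absence of a rate of convergence}\label{sec:rate}

In this section, constants may depend on the objects given by \textsc{Proposition \ref{prop:switch}}, and the symbols used only in its proof are free again.

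\subsection{The initial datum}
If the $\prog$-th program, on input $\prog$, halts with output $\sigma$ after exactly $N$ steps, set $\rho^{[\prog]}:=\rho^{n_0+N,\sigma}$. If $\prog\notin E_+\cup E_-$, set $\rho^{[\prog]}:=\rho^\infty$. This family is computable in every $L^p$. Indeed, after running the program for $N$ steps, either we know $\rho^{[\prog]}$, or we know that it is within $C_p2^{-N}$ of $\rho^\infty$.

We use one switch for each program and each time window $[\theta^{j+1},\theta^j]$. Fix a computable bijection $n\leftrightarrow(\prog,j)$ between $\mathbb N=\{0,1,\dots\}$ and $\mathbb N^2$, with $j\le n$. Define
\[
d_n:=4^{-n-2},\qquad\ell_n:=2^{-(n+n_1)^2},\qquad\rho_n(x):=\theta^{-j}\rho^{[\prog]}\Big(\frac{x-d_n}{\ell_n}\Big).
\]
Given a small $\eta>0$, fixed below, we take $n_1$ so large that
\begin{equation}\label{eq:eta}
\ell_n\le\eta d_n,\qquad\|\rho_n\|_{L^1}\le\|\rho_n\|_{L^4}\le\eta d_n^3,\qquad\forall n\ge0.
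\end{equation}
We regard these functions as defined on $\T$ and set
\[
\rho:=\sum_n\rho_n,\qquad\omega_0:=2\pi\Big(\rho-\int_{\T}\rho\Big).
\]
We have $\|\rho_n\|_{L^p}\le C_p\theta^{-n}\ell_n^{2/p}$ and $\|\nabla\rho_n\|_{L^r}\le C_r\theta^{-n}\ell_n^{2/r-1}$. Hence $\omega_0$ has the regularity and the computability stated in \textsc{Theorem \ref{thm:main}}.

Let $(u,\omega)$ be any Lagrangian solution, with flow $X_t$. Set $\rho_n(t):=(X_t)_\#\rho_n$ and $\rho(t):=\sum_n\rho_n(t)$. Then
\begin{equation}\label{eq:sup}
u=2\pi\sum_nK_{\T}\ast\rho_n(t),\qquad\|K_{\T}\ast\rho_n(t)\|_{L^\infty}\le C\eta d_n^3.
\end{equation}
Particles therefore move by at most $C\eta d_0^3$. For small $\eta$, all the switches stay in $\{|x|<1/4\}$, so we can use \eqref{eq:kernel}.

\begin{lemma}\label{lem:sep}
Let $\eta$ be small enough. For every $n$, every $t\in[0,1]$ and almost all $x,x'$ in $\bigcup_{l\ge n}\{\rho_l>0\}$, it holds
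\begin{equation}\label{eq:sep}
|X_t(x)-X_t(x')-(x-x')|\le d_n/100.
\end{equation}
Moreover, if $n\leftrightarrow(\prog,j)$, $\prog\in E_\sigma$ and $t\in[\theta^{j+1},\theta^j]$, then
\begin{equation}\label{eq:bit}
\sigma\re\big(\vartheta\,Q(\rho_n(t))\big)\ge\ell_n^8.
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{eq:sep} for all indices $l<n$. Then $\rho_l(t)$ stays at distance at least $d_l/2$ from the later switches. On the union of their supports, the velocity it generates is therefore $C\eta d_l$-Lipschitz. For the switches $l\ge n$ we use \eqref{eq:sup}. It follows that $\Delta:=X_t(x)-X_t(x')$ satisfies $|\dot\Delta|\le C\eta(|\Delta|+d_n)$, with $|\Delta(0)|\le2d_n$. For small $\eta$, this gives \eqref{eq:sep} for $n$, and hence for all indices by induction.

Consequently, $\rho_n(t)$ is a motion in the field $K_0\ast\rho(t)+\sum_{l\ne n}K\ast\rho_l(t)$. For small $\eta$, its strength is at most
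\[
C\eta+C\sum_{l\ne n}\frac{\eta d_l^3}{\max(d_l,d_n)^2}\le C\eta\le\delta.
\]
In the variables $(x-d_n)/\ell_n$ and $\theta^{-j}t$, this is a motion of $\rho^{[\prog]}$ in a field of strength at most $\theta^j\delta$. The change of variables divides $Q$ by $\theta^{-2j}\ell_n^8$, so \textsc{Proposition \ref{prop:switch}}(ii) gives \eqref{eq:bit}.
\end{proof}

\subsection{Reading the switches}
The position of a switch at time $t$ depends on the solution, so we locate the switches one after the other.

\begin{lemma}\label{lem:read}
There are a rational $c_1>0$ and an algorithm with the following property. Given $n\leftrightarrow(\prog,j)$ and a vector-valued trigonometric polynomial $v$ with rational coefficients, it always halts and returns a sign. If $\prog\in E_\sigma$ and $\dist_{L^2}(v,\mathcal S(t))\le c_1\ell_n^8$ for some $t\in[\theta^{j+1},\theta^j]$, this sign is $\sigma$.
\end{lemma}

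\begin{proof}
Suppose that $\|v-u(t)\|_{L^2}\le2c_1\ell_n^8$ for a Lagrangian solution $u$. Let $y_l$ be the centre of $\rho_l(t)$. Set $p_0:=d_0$, and $p_l:=y_{l-1}-3d_l$ for $l\ge1$. Then $\rho_l(t)$ is supported within $d_l/10$ of $p_l$, and all the other switches are at distance at least $2d_l/3$ from $p_l$. For $l=0$ this follows from \eqref{eq:sup}, and for $l\ge1$ from \eqref{eq:sep} with the indices smaller than $l$.

Let $\chi_l$ be the radial, piecewise affine cutoff equal to $1$ for $|x|\le d_l/4$ and to $0$ for $|x|\ge d_l/2$. For any $p$ with $|p-p_l|\le d_l/10$, we have $\chi_l(\cdot-p)\rho(t)=\rho_l(t)$. With $\varphi:=x^k\chi_l(x-p)$ and $0\le k\le4$, it follows that
\[
\int x^k\rho_l(t)=\Big(\int\varphi\Big)\Big(\int\rho\Big)-\frac1{2\pi}\int\nabla^\perp\varphi\cdot u(t).
\]
Here $\int\rho$ is a computable number and $\|\nabla\varphi\|_{L^2}\le C$. So, from $v$ and such a point $p$, we can compute rational approximations of these five complex moments with error at most $Cc_1\ell_n^8$.

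The mass of $\rho_l$ is at least $\ell_l^2/C$. If $c_1$ is small and $l<n$, we thus obtain $y_l$, and hence $p_{l+1}$, with error at most $d_{l+1}/10$. Starting from $p_0$, we reach $l=n$. Since $Q$ is a quadratic polynomial in the five moments, we obtain $\re(\vartheta Q(\rho_n(t)))$ with error less than $\ell_n^8$. The algorithm returns the sign of this approximation, which is $\sigma$ by \eqref{eq:bit}.

On an arbitrary input we run the same finite computation. If a division by zero occurs, a computed point $p$ leaves $\{|p|<1/4\}$, or the final value is zero, we return $+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that, for all $m\ge m_0$, more than half of the members of $\mathcal E_m$ are within $2^{-m}$ of $\mathcal S(t)$. Fix $j$ with $t\in[\theta^{j+1},\theta^j]$. Given $\prog$, let $n\leftrightarrow(\prog,j)$ and choose $m\ge m_0$ with $2^{-m}\le c_1\ell_n^8$. Apply \textsc{Lemma \ref{lem:read}} to every member of $\mathcal E_m$, and return the sign of the majority, or $+$ in case of a tie. This procedure always halts, and it returns $\sigma$ if $\prog\in E_\sigma$. It is a computable separator, which is a contradiction.
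\end{proof}

\begin{remark}\label{rem:dense}
The construction can be added to a background flow. Let $g$ be bounded and computable, have zero mean, and vanish on a disc. After a translation and a smaller choice of $d_0$, with $d_n=4^{-n}d_0$, we may assume that this disc is $\{|x|\le8d_0\}$. Choose a rational $T>0$ with $\|Tg\|_{L^4}\le\eta d_0^3$. For the datum $Tg+\omega_0$, the background stays at distance at least $d_0$ from the switches and adds at most $C\eta$ to the Lipschitz constants above. So the proofs are unchanged. Rescaling time, the conclusion of \textsc{Theorem \ref{thm:main}} on algorithms holds for $g+\omega_0/T$ and $t\in(0,T]$. Since $\omega_0\to0$ in $L^p$ as $n_1\to\infty$, such data are dense among zero-mean functions in $L^p(\T)$, for every $p<\infty$.
\end{remark}

\subsection{What can be computed}
The following is the standard effective compactness argument (compare \cite{JS,Simpson}), applied to \eqref{eq:alpha}. The value $\alpha=0$ stands for the Euler equations.

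\begin{lemma}\label{lem:effective}
Let $\omega_0$ be any zero-mean function that is computable in $L^2$.
\begin{itemize}
\item[(i)] The velocities $u^\alpha$, for rational $\alpha>0$, form a computable family in $C([0,1];L^2)$.
\item[(ii)] From any separator one can compute, in $C([0,1];L^2)$, the velocity of a Lagrangian solution of \eqref{eq:euler}.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $M>\|\omega_0\|_{L^2}$. Let $\mathcal K$ be the set of divergence-free, zero-mean $v\in C([0,1];L^2)$ with $\|\curl v(t)\|_{L^2}\le M$, whose Fourier coefficients are $M^2$-Lipschitz in time. This set is compact. We can compute arbitrarily fine finite nets in $\mathcal K$, made of trigonometric polynomials with piecewise affine rational coefficients. To see that they are fine, truncate the Fourier series, interpolate in time, multiply by a factor slightly less than $1$ and round.

For $v\in\mathcal K$, let $q:=\curl v$ and $u:=(\mathrm I-\alpha\Delta)^{-1}v$. For $k\in\mathbb Z^2$ and rational $t\in[0,1]$, set
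\[
R_{k,t}(v):=\widehat q(t,k)-\widehat{\omega_0}(k)+2\pi i\int_0^tk\cdot\widehat{uq}(s,k)\,ds.
\]
The common zero set $Z\subset\mathcal K$ of these functions corresponds exactly to the distributional solutions with $\|q(t)\|_{L^2}\le M$, because $|\widehat{uq}|\le M^2$ for such solutions. By \textsc{Theorem \ref{thm:ACS}}, $Z$ is a single point if $\alpha>0$. If $\alpha=0$, it is non-empty and consists of Lagrangian solutions.

An integration by parts shows that $R_{k,t}$ is Lipschitz on $\mathcal K$, with constant $CM|k|^2$. Call a set \emph{elementary} if it is the intersection of $Z$ with finitely many sets of the form $\{\|\cdot-v\|\le r\}$ or $\{\|\cdot-v\|\ge r\}$, where $v$ is a net point and $r$ is rational. Suppose that an elementary set is empty. By compactness, there are finitely many of its defining conditions such that every point of $\mathcal K$ violates one of them by a uniform margin. This can be certified on a sufficiently fine net. Hence there is a search that halts if and only if a given elementary set is empty.

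For (i), run this search in parallel on the sets $Z\cap\{\|\cdot-v\|\ge2^{-n}\}$, for all net points $v$. It halts for some $v$, and then $(\mathrm I-\alpha\Delta)^{-1}v$ is within $2^{-n}$ of $u^\alpha$.

For (ii), let $\mathfrak s$ be a separator, and let $Z_+$ and $Z_-$ be elementary sets, not both empty. We can compute the index $\prog$ of a program that ignores its input, runs the two searches in parallel, and returns $\sigma$ if it first finds that $Z_{-\sigma}$ is empty. If this program never halts, both sets are non-empty. If it halts with output $\sigma$, then $\mathfrak s(\prog)=\sigma$ and $Z_\sigma\neq\emptyset$. In both cases $Z_{\mathfrak s(\prog)}\ne\emptyset$. The same argument applies to finite unions of elementary sets, so we can select a non-empty member from any finite list of elementary sets with non-empty union. Using the nets, we select successively closed balls $B_n$ of radius $2^{-n}$ with $Z\cap B_1\cap\dots\cap B_n\ne\emptyset$. By compactness, there is a point of $Z$ that lies in every $B_n$, and the centres of the balls compute it.
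\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alpha}]
The convergence follows from \textsc{Theorem \ref{thm:ACS}}. If the upper limit were finite, there would be an integer $B$ with $\dist_{L^2}(u^{\alpha_n}(t),\mathcal S(t))\le B\gamma_n$ for all $n$. Given $m$, we could search for $n$ with $B\gamma_n\le2^{-m-1}$, and then compute $u^{\alpha_n}(t)$ with error at most $2^{-m-1}$ by \textsc{Lemma \ref{lem:effective}}(i). This contradicts \textsc{Theorem \ref{thm:main}}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Given approximations of an element of $\mathcal S(t)$ with error $2^{-m}$, the procedure in the proof of \textsc{Theorem \ref{thm:main}} computes a separator from them. The converse is \textsc{Lemma \ref{lem:effective}}(ii).
\end{proof}

\end{document}
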